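\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{es}[thm]{Example}

\title[The balanced Calabi--Yau problem]{The balanced Calabi--Yau problem in complex and hypercomplex geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
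We prove the Calabi--Yau conjecture for balanced metrics: on a compact complex manifold, every balanced class contains a metric with any prescribed Chern-Ricci form in the first Bott-Chern class. More precisely, in dimension at least three, every volume form smaller than that of a given balanced metric is attained in its class. We then determine, in terms of pluriclosed currents, the threshold up to which the multiples of a volume form are attained. Finally, we solve the corresponding problem for quaternionic balanced, quaternionic Gauduchon and balanced hyperhermitian metrics on compact hypercomplex manifolds of quaternionic dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

By Yau's theorem \cite{Yau}, the Ricci form of a compact K\"ahler manifold can be prescribed within each K\"ahler class. A central problem of non-K\"ahler geometry is to extend this result to \emph{balanced} metrics \cite{Mich}, that is, Hermitian metrics $\omega$ on a complex $n$-fold with $d\omega^{n-1}=0$. Such a metric has a \emph{balanced class} $[\omega^{n-1}]\in H^{n-1,n-1}_{\rm BC}(M,\R)$. Its Chern-Ricci form $\Ric^{\rm Ch}_\omega=-\sqrt{-1}\partial\bar\partial\log\omega^n$ represents $c_1^{\rm BC}(M)$.

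The \emph{balanced Calabi--Yau conjecture} predicts that every real representative of $c_1^{\rm BC}(M)$ is the Chern-Ricci form of a metric in any given balanced class. It originates in the work of Fu, Wang and Wu \cite{FWW} on the Hull--Strominger system; see also \cite{Fu}, \cite[Section 4]{Tos} and \cite{STW}. It was proved by Tosatti and Weinkove \cite{TW} when $M$ is K\"ahler, and by Sz\'ekelyhidi, Tosatti and Weinkove \cite{STW} when $M$ has an astheno-K\"ahler metric. Further cases were treated in \cite{Geo}, and Chern-Ricci flat examples were obtained by gluing in \cite{FGi,GS}. To our knowledge, the general case has remained open.

All manifolds below are connected, and all data are smooth unless otherwise stated. Our first result is the following.

\begin{thm}\label{T1}
Let $(M,\omega_0)$ be a compact Hermitian manifold of complex dimension $n\ge3$, and let $\mu$ be a positive volume form with $\mu<\omega_0^n$ everywhere. Then there are a Hermitian metric $\omega$ and a real $(n-2,n-2)$-form $\gamma$ such that
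\begin{equation}\label{eq:main}
\omega^{n-1}=\omega_0^{n-1}+\sqrt{-1}\partial\bar\partial\gamma\,,\qquad \omega^n=\mu\,.
\end{equation}
\end{thm}

\noindent The Chern-Ricci form is unchanged when the volume form is multiplied by a constant, so the conjecture follows.

\begin{cor}\label{C1}
Let $(M,\omega_0)$ be a compact balanced manifold of dimension $n\ge2$. Every real representative of $c_1^{\rm BC}(M)$ is the Chern-Ricci form of a balanced metric in the class $[\omega_0^{n-1}]$. In particular, if $c_1^{\rm BC}(M)=0$, then each balanced class contains a Chern-Ricci flat metric.
\end{cor}

We say that $\mu$ is \emph{attained} if \eqref{eq:main} has a solution. The inequality $\mu<\omega_0^n$ can be replaced by a numerical condition. Let $T$ be a positive $(1,1)$-current. There are a finite measure $\nu$ and a bounded Borel semipositive $(1,1)$-form $\tau$ such that $\int_M T\wedge\Psi=\int_M(\tau\wedge\Psi/\mu)\,d\nu$ for all test forms $\Psi$. We set
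\[
V_\mu(T):=\int_M(\tau^n/\mu)^{1/n}\,d\nu\,.
\]
By homogeneity this number is independent of the choice of $(\tau,\nu)$.

\begin{thm}\label{T2}
Let $(M,\omega_0)$ be a compact Hermitian manifold of dimension $n\ge3$, and let $\mu$ be a positive volume form. Put
\[
\lambda:=\inf_T\left(\frac{\int_MT\wedge\omega_0^{n-1}}{V_\mu(T)}\right)^{\frac n{n-1}},
\]
where $T$ ranges over the positive $\partial\bar\partial$-closed $(1,1)$-currents with $V_\mu(T)>0$, and $\inf\emptyset=+\infty$. Then $\lambda>0$, and $c\mu$ is attained for $0<c<\lambda$ but not for $c>\lambda$.

If $\omega_0$ is K\"ahler, then $\mu$ is attained if and only if $\int_M\mu\le\int_M\omega_0^n$.
\end{thm}

\noindent The last statement extends results of \cite{FWW} on constant multiples of a Ricci-flat K\"ahler volume form, where existence was obtained on tori. The formula for $\lambda$ resembles the volume of curve classes studied by Lehmann and Xiao \cite{LX}.

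\smallskip
The same problem arises on a hypercomplex manifold $(M,I,J,K)$ of real dimension $4n$. There a hyperhermitian metric is described by the $(2,0)$-form $\Omega=\frac12(\omega_J+\sqrt{-1}\omega_K)$, and $\partial_J:=J^{-1}\bar\partial J$ takes the place of $\bar\partial$. The metric is \emph{quaternionic balanced} if $\partial\Omega^{n-1}=0$, \emph{quaternionic strongly Gauduchon} if $\partial\Omega^{n-1}$ is $\partial_J$-exact, and \emph{quaternionic Gauduchon} if $\partial\partial_J\Omega^{n-1}=0$. The volume of such metrics was prescribed in \cite{GZ} on flat hyperk\"ahler manifolds and in \cite{FXZ} on all compact hyperk\"ahler manifolds. For $n\ge3$ we need no hypothesis on the hypercomplex structure.

\begin{thm}\label{T3}
Let $(M,I,J,K,\Omega_0)$ be a compact hyperhermitian manifold of quaternionic dimension $n\ge3$, and let $f\in C^\infty(M,\R)$ be negative. Each of the equations
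\begin{align}
\Omega^{n-1}&=\Omega_0^{n-1}+\partial\partial_J\gamma\,,&&\gamma\in\Lambda_I^{2n-4,0}M\,,\label{eq:Q1}\\
\Omega^{n-1}\wedge\bar\Omega^n&=\Omega_0^{n-1}\wedge\bar\Omega_0^n+\partial\partial_J\gamma\,,&&\gamma\in\Lambda_I^{2n-4,2n}M\,,\label{eq:Q2}
\end{align}
has a solution in which $\Omega$ is a hyperhermitian metric with $\Omega^n=\mathrm e^f\Omega_0^n$.
\end{thm}

Following Fusi and Gentili \cite{FG}, define $\alpha_\Omega$ by $\partial\bar\Omega^n=\alpha_\Omega\wedge\bar\Omega^n$. The class of $\partial_J\alpha_\Omega$ modulo $\partial\partial_J$-exact forms is their first quaternionic Bott-Chern class $c_1^{\rm qBC}(M,I,J)$. A form $\eta$ of even degree is \emph{q-real} if $J\bar\eta=\eta$.

\begin{cor}\label{C2}
Let $M$ be a compact hypercomplex manifold of quaternionic dimension $n\ge3$.
\begin{enumerate}
\item Suppose that $M$ has a hyperhermitian metric which is quaternionic balanced, quaternionic strongly Gauduchon, quaternionic Gauduchon, balanced or Gauduchon. Then every q-real representative of $c_1^{\rm qBC}(M,I,J)$ equals $\partial_J\alpha_\Omega$ for a metric $\Omega$ of the same kind.
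\item Suppose that the Obata holonomy lies in $\mathrm{SL}(n,\H)$. Then $M$ has a quaternionic Gauduchon metric with $\Omega^n$ holomorphic. If $M$ has a quaternionic balanced metric, then it has one which is also balanced, Chern-Ricci flat and Bismut-Ricci flat for every induced complex structure.
\end{enumerate}
\end{cor}

Our setting resembles the way special metrics are treated in \cite{FG}, which builds on \cite{Mich}. The curvature term $\partial_J\alpha_\Omega$ depends only on the top power of the metric. The special conditions are instead linear in its $(n-1)$-th power, which ranges over a convex cone. The problem therefore becomes one of prescribing a determinant on an affine slice of this cone. A duality with currents, similar to that used in \cite[Proposition 4.4]{FG}, then leads to Theorem \ref{T2}.

The usual approach restricts $\gamma$ to a function times a fixed form. We use the other components of $\gamma$ as well. For $n\ge3$, the symbol of $\partial\bar\partial$ allows one to add a traceless $2\times2$ block to $\omega^{n-1}$. Rotating this block rapidly lowers the determinant by a chosen factor, up to a small error. Oscillations of this kind go back to Nash \cite{Nash} and to convex integration \cite{Gro}, and one-variable solutions on tori appear in \cite{FWW}. The main work is to remove the error and obtain an exact smooth solution.

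The resulting metrics are not unique, and we make no claim about the scalar form-type equation of \cite{FWW}. Theorems \ref{T1} and \ref{T3} fail for $n=2$, as Stokes' theorem shows on a flat torus.

\smallskip
Section \ref{S2} sets up a common notation for the complex and hypercomplex cases. Section \ref{S3} contains the oscillatory construction. Theorems \ref{T1} and \ref{T3} and their corollaries are proved in Section \ref{S4}, and Theorem \ref{T2} in Section \ref{S5}. Section \ref{S6} gives examples.

\section{Preliminary results}\label{S2}

\subsection{Hermitian and hyperhermitian structures}
Let $M$ be compact and either complex or hypercomplex. Accordingly, let $\K=\C$ or $\H$. Put $\ell:=\dim_\R\K$ and $\dim_\R M=\ell n$, with $n\ge3$. By a \emph{metric} we mean a Hermitian or a hyperhermitian one, respectively. We use the following notation, in which $\xi$ is a real covector:
\[
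\begin{array}{c|c|c}
&\K=\C&\K=\H\\ \hline
\text{bundle }\A^k&\text{real }(k,k)\text{-forms}&\text{q-real }(2k,0)\text{-forms}\\
\text{fundamental form }F_g&\omega&\Omega\\
\kappa(\xi)\in\A^1&2\sqrt{-1}\,\xi^{1,0}\wedge\xi^{0,1}&2\,\xi^{1,0}\wedge J^{-1}\xi^{0,1}
\end{array}
\]
The map $\kappa$ is quadratic, and $\kappa(q\xi)=|q|^2\kappa(\xi)$ for $q\in\K$. Its values are decomposable complex $2$-forms and span $\A^1$. If $\xi_1,\dots,\xi_n$ is a $g$-orthonormal $\K$-basis of $T^*_xM$, then
\begin{equation}\label{eq:F}
F_g=\kappa(\xi_1)+\dots+\kappa(\xi_n)\,.
\end{equation}

\begin{defn}
A second-order linear differential operator $D\colon C^\infty(\A^{n-2})\to C^\infty(\A^{n-1})$ is \emph{admissible} if its principal symbol at $\xi$ is $\gamma\mapsto\kappa(\xi)\wedge\gamma$. Here symbols are formed by replacing $\partial/\partial x^i$ with the $i$-th component of $\xi$.
\end{defn}

For $\K=\C$ the operator $2\sqrt{-1}\partial\bar\partial$ is admissible. For $\K=\H$, the identity $\partial\partial_J=-\partial_J\partial$ implies that $\partial\partial_J$ commutes with $\eta\mapsto J\bar\eta$, so $2\partial\partial_J$ is admissible. Given a metric $\Omega_0$, the formula
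\begin{equation}\label{eq:twisted}
D\gamma\wedge\bar\Omega_0^n=2\partial\partial_J(\gamma\wedge\bar\Omega_0^n)
\end{equation}
defines a third admissible operator.

\subsection{Positive forms and determinants}
Fix a background metric $h$. We associate with $\Psi\in\A^{n-1}$ an $h$-symmetric endomorphism of $T^*M$, denoted by the same letter, through
\[
h(\Psi\xi,\xi)\,F_h^n=n\,\kappa(\xi)\wedge\Psi\,.
\]
The wedge pairing $\A^1\times\A^{n-1}\to\A^n$ is perfect. Hence this identifies $\A^{n-1}$ with the symmetric endomorphisms commuting with $\K$. Positivity, inverses, traces and determinants always refer to these \emph{real} endomorphisms.

\begin{lem}\label{L:alg}
Let $g$ be a metric, $\Psi:=F_g^{n-1}$ and $v_g:=F_g^n/F_h^n$.
\begin{enumerate}[(a)]
\item Let $\xi_1,\dots,\xi_n$ be a $g$-orthonormal $\K$-basis, and set $E_j:=(n-1)!\bigwedge_{i\ne j}\kappa(\xi_i)$. Then $\Psi^{-1}E_j$ is the $g$-orthogonal projection onto $\K\xi_j$, and
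\[
\Psi=\sum_{j=1}^nE_j\,,\qquad \kappa(\xi_n)\wedge F_g^{n-2}=\frac1{n-1}\sum_{j=1}^{n-1}E_j\,.
\]
\item For $s\in\{0,1\}$, the map $g\mapsto v_g^sF_g^{n-1}$ is a bijection from metrics to positive definite sections of $\A^{n-1}$, and
\[
\det(v_g^sF_g^{n-1})=v_g^{\ell(n-1+sn)}\,.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi^{(j)}$ be the component of $\xi$ in $\K\xi_j$. The other components disappear after wedging with $E_j$, so $n\kappa(\xi)\wedge E_j=|\xi^{(j)}|_g^2F_g^n$. Together with \eqref{eq:F}, this proves (a).

In particular, the quadratic form of $\Psi$ is $v_g|\xi|_g^2$. The real determinant of $g$ relative to $h$ is $v_g^\ell$, which gives the formula in (b). A positive definite section has quadratic form $|\xi|^2_{g'}$ for a unique metric $g'$. It equals $v_g^sF_g^{n-1}$ exactly when $g=ag'$ with $a^{(s+1)n-1}v_{g'}^{s+1}=1$, and this determines the positive function $a$.
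\end{proof}

\noindent For $s=0$, the bijection is that of \cite{Mich} and \cite[Lemma 2.2]{FG}.

\subsection{Scalar elliptic operators}
Fix an admissible operator $D$, and put
\[
\chi:=F_h^{n-2}\,,\qquad Pu:=D(u\chi)\,,\quad u\in C^\infty(M,\R)\,.
\]
By Lemma \ref{L:alg}, the symbol $\kappa(\xi)\wedge\chi$ of $P$ is semipositive with kernel $\K\xi$ for $\xi\neq0$. Therefore, for every field $G$ of positive definite symmetric endomorphisms, the scalar operator
\[
L_Gu:=\tr(G\,Pu)
\]
is elliptic. Its ellipticity constants are controlled by upper and lower bounds for $G$.

Let $U=\{|x|<r\}$ be a ball whose closure lies in a real coordinate chart. We call $U$ \emph{small} if the function $b:=2r^2-|x|^2$ satisfies $Pb<0$ on $\bar U$. We have
\[
Pb=-2\sum_i\kappa(dx^i)\wedge\chi+O(r)
\]
on $\bar U$, and the sum is positive definite. Thus every point is the centre of small balls of arbitrarily small radius. Note that smallness does not involve $G$.

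\begin{lem}\label{L:dir}
Let $U$ be small, and let $G$ be smooth with $G\ge c\,\mathrm{Id}$, where $c>0$. For each $e\in C^{1/2}(\bar U)$ there is a unique $u\in C^{2,1/2}(\bar U)$ with $L_Gu=e$ and $u|_{\partial U}=0$. Moreover, $\sup|u|\le Cc^{-1}\sup|e|$ with $C$ independent of $G$.
\end{lem}

\begin{proof}
Choose $\delta>0$ with $Pb\le-\delta\,\mathrm{Id}$. The elliptic operator $w\mapsto L_G(bw)$ has zeroth-order coefficient $L_Gb\le-c\delta$. Its Dirichlet problem is therefore uniquely solvable \cite[Theorem 6.14]{GT}. Evaluating the equation at a positive maximum or a negative minimum gives $\sup|w|\le(c\delta)^{-1}\sup|e|$. Take $u=bw$.
\end{proof}

\begin{lem}\label{L:uc}
If $G$ is smooth and positive definite on $M$ and $W\subseteq M$ is non-empty and open, then $C^\infty(M)=L_GC^\infty(M)+C_c^\infty(W)$.
\end{lem}

\begin{proof}
The range of $L_G$ is the $L^2$-orthogonal complement of the finite-dimensional space $\ker L_G^*$. We use Aronszajn's theorem \cite{Aro}: on a connected manifold, a solution of a homogeneous scalar second-order elliptic equation with smooth real coefficients is zero if it vanishes on a non-empty open set. Hence no non-zero element of $\ker L_G^*$ is orthogonal to $C_c^\infty(W)$. The map $C_c^\infty(W)\to(\ker L_G^*)^*$ is thus onto.
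\end{proof}

\section{Lowering the determinant}\label{S3}

This section is devoted to the following statement.

\begin{prop}\label{P:step}
Let $D$ be admissible, let $\Psi\in C^\infty(\A^{n-1})$ be positive definite, and let $U$ be a small ball. For every $\rho\in C_c^\infty(U,\R)$ with $|\rho|<1$ there is $\gamma\in C^\infty(\A^{n-2})$ such that
\[
\Psi+D\gamma>0\,,\qquad\det(\Psi+D\gamma)=(1-\rho^2)^\ell\det\Psi\quad\text{on }M\,.
\]
\end{prop}

\noindent The form $\gamma$ is not required to have support in $U$. We may assume $\rho\not\equiv0$, and we write
\[
f_*:=\log\det\Psi+\ell\log(1-\rho^2)\,.
\]
We first construct solutions with error $O(\epsilon^6)$, oscillating at scale $\epsilon$. We then find a right inverse of the linearised operator with norm $O(\epsilon^{-2})$, and conclude by a contraction argument.

\subsection{Oscillating forms}
Let $\T:=\R/2\pi\mathbb Z$, with variable $t$, and let $x^1$ be the first coordinate on $U$. Denote by $\mathcal F$ the space of smooth real functions on $M\times\T$ which are independent of $t$ for $x$ outside some compact subset of $U$.

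Denote by $\mathcal P$ the space of pairs $p=(p',p'')$, where $p'\in C^\infty(\A^{n-2})$ and $p''(x,t)\in\A^{n-2}_x$ is smooth with compact support in $U\times\T$. For $\epsilon>0$ such a pair defines a smooth form on $M$,
\[
p^\epsilon(x):=p'(x)+\epsilon^2p''(x,x^1/\epsilon)\,.
\]
The chain rule gives
\begin{equation}\label{eq:chain}
\begin{split}
Dp^\epsilon&=(D_0p+\epsilon D_1p+\epsilon^2D_2p)\big|_{t=x^1/\epsilon}\,,\\
D_0p&=Dp'+\kappa(dx^1)\wedge\partial_t^2p''\,.
\end{split}
\end{equation}
Here $D_1p$ and $D_2p$ are smooth, linear in $p''$, independent of $\epsilon$ and supported in $\supp p''$.

By Lemma \ref{L:alg} we can write $\Psi=F_g^{n-1}$. Since $U$ is a ball, it carries a smooth $g$-orthonormal $\K$-coframe $\xi_1,\dots,\xi_n$ with $\xi_n=dx^1/|dx^1|_g$. As $n\ge3$, we can rotate the first two elements while keeping $\xi_n$ fixed:
\[
\xi_1(t):=\cos t\,\xi_1+\sin t\,\xi_2\,,\qquad\xi_2(t):=-\sin t\,\xi_1+\cos t\,\xi_2\,.
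\]
Let $E_1,\dots,E_n$ be the forms of Lemma \ref{L:alg} for the rotated coframe. Define
\[
\sigma:=\frac{(n-1)!}{4|dx^1|_g^2}\,\bigl(\kappa(\xi_1(t))-\kappa(\xi_2(t))\bigr)\wedge\bigwedge_{j=3}^{n-1}\kappa(\xi_j)\,,
\]
the last product being $1$ if $n=3$. Since $\kappa$ is quadratic, $\sigma$ is a linear combination of $\cos2t$ and $\sin2t$. So $\partial_t^2\sigma=-4\sigma$, and
\begin{equation}\label{eq:sigma}
\kappa(dx^1)\wedge\partial_t^2\sigma=E_1-E_2\,.
\end{equation}

Set $p_0:=(0,\rho\sigma)$ and $\Phi:=\Psi+D_0p_0$. Outside $\supp\rho$ we have $\Phi=\Psi$, and on $U\times\T$
\begin{equation}\label{eq:Phi}
\Phi=(1+\rho)E_1+(1-\rho)E_2+E_3+\dots+E_n\,.
\end{equation}
It follows that $\Phi>0$ and $\log\det\Phi=f_*$ on $M\times\T$.

\begin{lem}\label{L:onto}
The linear map $\mathcal L\colon\mathcal P\to\mathcal F$ given by $\mathcal Lp:=\tr(\Phi^{-1}D_0p)$ is surjective.
\end{lem}

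\begin{proof}
First take $p=(0,wF_g^{n-2})$ with $w\in C_c^\infty(U\times\T)$. Lemma \ref{L:alg} and \eqref{eq:Phi} give
\[
\mathcal Lp=\frac{\ell\,|dx^1|_g^2}{n-1}\left(\frac2{1-\rho^2}+n-3\right)\partial_t^2w\,.
\]
The coefficient is positive and independent of $t$. An element of $\mathcal F$ with zero mean in $t$ has compact support in $U\times\T$. Integrating twice in $t$, we see that all such elements lie in the range of $\mathcal L$.

Next take $p=(0,a\sigma)$ with $a\in C_c^\infty(U)$. By \eqref{eq:sigma},
\[
\mathcal Lp=\ell a\left(\frac1{1+\rho}-\frac1{1-\rho}\right)=-\frac{2\ell\rho\,a}{1-\rho^2}\,.
\]
Hence the range contains $C_c^\infty(W)$, where $W:=\{\rho\ne0\}\neq\emptyset$.

Finally take $p=(u\chi,0)$ with $u\in C^\infty(M)$. The mean of $\mathcal Lp$ in $t$ is $L_Gu$, where $G>0$ is the mean of $\Phi^{-1}$. By the first step, $L_Gu$ itself lies in the range. Lemma \ref{L:uc} now shows that the range contains $C^\infty(M)$. Since it also contains the functions of zero mean, it is all of $\mathcal F$.
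\end{proof}

\subsection{Approximate solutions}
For $0<\epsilon\le1$, we equip $C^{1/2}(M)$ with the norm
\[
\|e\|_\epsilon:=\sup|e|+\epsilon^{1/2}[e]_{1/2}\,,
\]
where $[\,\cdot\,]_{1/2}$ is the H\"older seminorm. For tensors we use a fixed finite atlas. From now on, constants are independent of $\epsilon$. Products satisfy $\|e_1e_2\|_\epsilon\le C\|e_1\|_\epsilon\|e_2\|_\epsilon$. Moreover, suppose that $a(x,t,\epsilon)$ is smooth up to $\epsilon=0$ and independent of $t$ outside a fixed compact subset of $U$. Then
\begin{equation}\label{eq:bounded}
\|a(x,x^1/\epsilon,\epsilon)\|_\epsilon\le C\,,
\end{equation}
because this function is bounded and has gradient $O(\epsilon^{-1})$.

We choose $p_1,\dots,p_5\in\mathcal P$ inductively, so that the forms
\[
\Phi_k(x,t,\epsilon):=\Psi+\sum_{j=0}^k\epsilon^j(D_0+\epsilon D_1+\epsilon^2D_2)p_j
\]
satisfy
\begin{equation}\label{eq:formal}
\log\det\Phi_k=f_*+O(\epsilon^{k+1})\,.
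\end{equation}
For small $\epsilon$ the left-hand side is smooth in $(x,t,\epsilon)$, and \eqref{eq:formal} refers to its Taylor expansion in $\epsilon$. The case $k=0$ follows from \eqref{eq:Phi}. Suppose that $k\ge1$ and
\[
\log\det\Phi_{k-1}=f_*+\epsilon^ke_k+O(\epsilon^{k+1})\,.
\]
Then $e_k\in\mathcal F$. Adding the term with index $k$ changes the left-hand side by $\epsilon^k\mathcal Lp_k+O(\epsilon^{k+1})$. By Lemma \ref{L:onto} we can take $\mathcal Lp_k=-e_k$, which completes the induction.

Now define
\[
\Psi_\epsilon:=\Psi+D\Bigl(\sum_{j=0}^5\epsilon^jp_j^\epsilon\Bigr)=\Phi_5(x,x^1/\epsilon,\epsilon)\,.
\]
By \eqref{eq:bounded} and \eqref{eq:formal}, for small $\epsilon$ we have
\begin{equation}\label{eq:approx}
\begin{gathered}
C^{-1}\mathrm{Id}\le\Psi_\epsilon\le C\,\mathrm{Id}\,,\qquad\|\Psi_\epsilon^{-1}\|_\epsilon\le C\,,\\
\|\log\det\Psi_\epsilon-f_*\|_\epsilon\le C\epsilon^6\,.
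\end{gathered}
\end{equation}
Fix a compact set $Z\subset U$ such that $p_0'',\dots,p_5''$ are supported in $Z\times\T$. On $M\setminus Z$, every derivative of $\Psi_\epsilon$ is bounded uniformly in $\epsilon$.

\subsection{The linearised equation}
Write
\[
\Lambda_\epsilon\gamma:=\tr(\Psi_\epsilon^{-1}D\gamma)\,,\qquad L_\epsilon u:=\Lambda_\epsilon(u\chi)\,.
\]

\begin{lem}\label{L:inverse}
For small $\epsilon$ there is a linear map $R_\epsilon\colon C^{1/2}(M)\to C^{2,1/2}(\A^{n-2})$ such that
\[
\Lambda_\epsilon R_\epsilon e=e\,,\qquad\|DR_\epsilon e\|_\epsilon\le C\epsilon^{-2}\|e\|_\epsilon\,.
\]
Each $R_\epsilon e$ is the sum of a smooth form and a form $u\chi$ with $u\in C^{2,1/2}(M)$.
\end{lem}

\begin{proof}
We first solve the equation locally. Cover $M$ by small balls $U_0=U,U_1,\dots,U_k$ with $\bar U_j\cap Z=\emptyset$ for $j\ge1$. Let $\{\eta_j\}$ be a subordinate partition of unity, and choose $\zeta_j\in C_c^\infty(U_j)$ equal to $1$ near $\supp\eta_j$. Since $\eta_0=1$ on $Z$, each set $\supp d\zeta_j$ is disjoint from $Z\cup\supp\eta_j$.

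Given $e$, let $u_j$ solve $L_\epsilon u_j=\eta_je$ on $U_j$ with zero boundary values. Lemma \ref{L:dir} and \eqref{eq:approx} give
\begin{equation}\label{eq:sup}
\sup|u_j|\le C\sup|e|\,.
\end{equation}
Rescale a ball of radius $2\epsilon$ centred in $\supp\zeta_j$ to radius $2$. By \eqref{eq:approx}, the operator $\epsilon^2L_\epsilon$ becomes uniformly elliptic with uniformly bounded $C^{1/2}$ coefficients. The interior Schauder estimate \cite[Theorem 6.2]{GT} and \eqref{eq:sup} yield
\[
\epsilon^i\bigl(\sup|\nabla^iu_j|+\epsilon^{1/2}[\nabla^iu_j]_{1/2}\bigr)\le C\|e\|_\epsilon\,,\qquad i=0,1,2\,,
\]
on the concentric ball of radius $\epsilon$. For points at distance at least $\epsilon$, the weighted H\"older quotient is controlled by the supremum. Thus the form $S_\epsilon e:=\sum_j\zeta_ju_j\chi$ satisfies
\begin{equation}\label{eq:S}
\|DS_\epsilon e\|_\epsilon\le C\epsilon^{-2}\|e\|_\epsilon\,.
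\end{equation}

We have $\Lambda_\epsilon S_\epsilon e=e+y$, where $y:=\sum_j[L_\epsilon,\zeta_j]u_j$. The $j$-th commutator has order one and is supported in $\supp d\zeta_j$. On a fixed neighbourhood of that set, $L_\epsilon u_j=0$ and the coefficients of $L_\epsilon$ have uniformly bounded derivatives. There the interior Schauder estimate applies without rescaling, and \eqref{eq:sup} gives
\begin{equation}\label{eq:y}
\|y\|_{C^1}\le C_1\|e\|_\epsilon\,.
\end{equation}

Since \eqref{eq:y} loses no power of $\epsilon$, finitely many oscillating forms suffice to remove most of $y$. Fix a finite smooth partition of unity $\{\phi_i\}$ whose supports have diameter at most $1/(4C_1)$, and fix points $z_i\in\supp\phi_i$. Then
\[
\Bigl\|y-\sum_iy(z_i)\phi_i\Bigr\|_\epsilon\le\Bigl(\frac14+C\epsilon^{1/2}\Bigr)\|e\|_\epsilon\,.
\]
By Lemma \ref{L:onto} there are $r_i\in\mathcal P$, independent of $\epsilon$ and $e$, with $\mathcal Lr_i=\phi_i$. From \eqref{eq:chain}, \eqref{eq:bounded} and $\Phi_5|_{\epsilon=0}=\Phi$ we obtain
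\[
\|Dr_i^\epsilon\|_\epsilon\le C\,,\qquad\|\Lambda_\epsilon r_i^\epsilon-\phi_i\|_\epsilon\le C\epsilon\,.
\]
The linear map $S'_\epsilon e:=S_\epsilon e-\sum_iy(z_i)r_i^\epsilon$ therefore still satisfies \eqref{eq:S}. For small $\epsilon$ it also satisfies
\[
\|\Lambda_\epsilon S'_\epsilon e-e\|_\epsilon\le\tfrac12\|e\|_\epsilon\,.
\]
So $\Lambda_\epsilon S'_\epsilon$ is invertible on $C^{1/2}(M)$, with inverse of norm at most $2$. The map $R_\epsilon:=S'_\epsilon(\Lambda_\epsilon S'_\epsilon)^{-1}$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:step}]
For a section $X$ of $\A^{n-1}$ with $\|X\|_\epsilon$ small, write
\[
\log\det(\Psi_\epsilon+X)=\log\det\Psi_\epsilon+\tr(\Psi_\epsilon^{-1}X)+Q_\epsilon(X)\,,
\]
where $Q_\epsilon(X)=\sum_{k\ge2}\frac{(-1)^{k-1}}k\tr\bigl((\Psi_\epsilon^{-1}X)^k\bigr)$. By \eqref{eq:approx} and the product inequality,
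\[
\|Q_\epsilon(X)-Q_\epsilon(Y)\|_\epsilon\le C(\|X\|_\epsilon+\|Y\|_\epsilon)\|X-Y\|_\epsilon
\]
on a ball about $0$ whose radius is independent of $\epsilon$.

Consider the map
\[
\mathcal N(e):=f_*-\log\det\Psi_\epsilon-Q_\epsilon(DR_\epsilon e)
\]
on the closed ball $\|e\|_\epsilon\le\epsilon^5$ of $C^{1/2}(M)$. On this ball $\|DR_\epsilon e\|_\epsilon\le C\epsilon^3$ by Lemma \ref{L:inverse}. Consequently
\[
\|\mathcal N(e)\|_\epsilon\le C\epsilon^6\,,\qquad\|\mathcal N(e)-\mathcal N(e')\|_\epsilon\le C\epsilon\|e-e'\|_\epsilon\,.
\]
For small $\epsilon$, then, $\mathcal N$ is a contraction of the ball. Its fixed point $e$ satisfies
\[
\Psi_\epsilon+DR_\epsilon e>0\,,\qquad\log\det(\Psi_\epsilon+DR_\epsilon e)=f_*\,.
\]

It remains to prove smoothness. By Lemma \ref{L:inverse}, $\Psi_\epsilon+DR_\epsilon e=\Psi'+Pu$ with $\Psi'$ smooth and $u\in C^{2,1/2}(M)$. The scalar equation $\log\det(\Psi'+Pu)=f_*$ has smooth data. It is elliptic at $u$, since its linearisation is $L_G$ with $G=(\Psi'+Pu)^{-1}$. Hence $u$ is smooth by elliptic regularity \cite[Lemma 17.16]{GT}, and we may take $\gamma=\sum_{j=0}^5\epsilon^jp_j^\epsilon+R_\epsilon e$.
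\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T3}}\label{S4}

Both theorems are instances of the next result.

\begin{prop}\label{P:global}
Let $D$ be admissible, let $\Psi_0\in C^\infty(\A^{n-1})$ be positive definite, and let $w\in C^\infty(M,\R)$ be positive. There is $\gamma\in C^\infty(\A^{n-2})$ such that $\Psi_0+D\gamma>0$ and $\det(\Psi_0+D\gamma)=\mathrm e^{-\ell w}\det\Psi_0$.
\end{prop}

\begin{proof}
Cover $M$ by small balls $U_1,\dots,U_N$, and choose $\psi_j\in C_c^\infty(U_j)$ with $\sum_j\psi_j^2=1$. The function $a(s):=(1-\mathrm e^{-s})/s$, with $a(0)=1$, is smooth and positive. Hence
\[
\rho_j:=\psi_j\sqrt{w\,a(\psi_j^2w)}
\]
belongs to $C_c^\infty(U_j)$, and $1-\rho_j^2=\mathrm e^{-\psi_j^2w}$.

Smallness of a ball depends only on $D$ and the fixed metric $h$. We can therefore apply Proposition \ref{P:step} successively with $\rho_1,\dots,\rho_N$. Altogether the determinant is multiplied by $\prod_j(1-\rho_j^2)^\ell=\mathrm e^{-\ell w}$.
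\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} and Corollary \ref{C1}]
Let $h$ be the metric of $\omega_0$, and write $\mu=\mathrm e^f\omega_0^n$ with $f<0$. Apply Proposition \ref{P:global} with $D=2\sqrt{-1}\partial\bar\partial$, $\Psi_0=\omega_0^{n-1}$ and $w=-(n-1)f$. By Lemma \ref{L:alg}, the resulting form is $\omega^{n-1}$ for a metric $g$ with $v_g=\mathrm e^f$. This proves the theorem.

For $n=2$ balanced metrics are K\"ahler, and the corollary is Yau's theorem. Let $n\ge3$. A real representative of $c_1^{\rm BC}(M)$ has the form $\Ric^{\rm Ch}_{\omega_0}-\sqrt{-1}\partial\bar\partial f$ with $f$ real. After subtracting a constant we have $f<0$. The solution of \eqref{eq:main} with $\mu=\mathrm e^f\omega_0^n$ is balanced, lies in the class of $\omega_0$, and has the required Chern-Ricci form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $h$ be the metric of $\Omega_0$, and let $\Psi_0=\Omega_0^{n-1}$. For \eqref{eq:Q1}, apply Proposition \ref{P:global} with $D=2\partial\partial_J$ and $w=-(n-1)f$, and then Lemma \ref{L:alg} with $s=0$.

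For \eqref{eq:Q2}, use the operator \eqref{eq:twisted} and $w=-(2n-1)f$. Lemma \ref{L:alg} with $s=1$ gives a metric with $v_g=\mathrm e^f$ and $v_g\Omega^{n-1}=\Omega_0^{n-1}+D\gamma$. Wedging this identity with $\bar\Omega_0^n$ gives \eqref{eq:Q2}, because $v_g\bar\Omega_0^n=\bar\Omega^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $\Omega_0$ be the metric given in (1). A q-real representative of $c_1^{\rm qBC}(M,I,J)$ can be written as $\partial_J\alpha_{\Omega_0}-\partial\partial_Jf$. Taking q-real parts and subtracting a constant, we may assume that $f$ is real and negative. If $\Omega^n=\mathrm e^f\Omega_0^n$, then $\alpha_\Omega=\alpha_{\Omega_0}+\partial f$, so $\partial_J\alpha_\Omega$ is this representative.

Equation \eqref{eq:Q1} leaves $\partial\Omega^{n-1}$ unchanged, so it preserves the three quaternionic conditions. By \cite[Lemmas 2.8 and 2.9]{FG}, a hyperhermitian metric is balanced exactly when $\Omega^{n-1}\wedge\bar\Omega^n$ is $\partial$-closed, and Gauduchon exactly when this form is $\partial\partial_J$-closed. Both conditions are preserved by \eqref{eq:Q2}. This proves (1).

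Under the hypothesis of (2), there are a quaternionic Gauduchon metric $\Omega_0$ \cite[Proposition 16]{GLV} and a metric $\Omega_1$ with $\alpha_{\Omega_1}=0$ \cite[Proposition 3.5]{FG}. Solve \eqref{eq:Q1} with $\Omega^n=c\,\Omega_1^n$ for a small constant $c>0$. Then $\Omega$ is quaternionic Gauduchon and $\alpha_\Omega=0$, so $\Omega^n$ is holomorphic.

If $\Omega_0$ is chosen quaternionic balanced, the form $\beta$ defined by $\partial\Omega^{n-1}=\beta\wedge\Omega^{n-1}$ vanishes as well. By \cite[Proposition 2.6]{FG}, the Lee, Chern-Ricci and Bismut-Ricci forms for an induced complex structure $L$ are $\alpha+\bar\alpha+\beta+\bar\beta$, $dL(\alpha+\bar\alpha)$ and $-dL(\beta+\bar\beta)$, respectively. All three are therefore zero.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

We use the arithmetic-geometric mean inequality in the following form. If $\omega$ is a Hermitian metric with $\omega^n=c\mu$ and $\tau$ is a semipositive $(1,1)$-form, then
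\begin{equation}\label{eq:AG}
\frac{\tau\wedge\omega^{n-1}}\mu\ge c^{\frac{n-1}n}\left(\frac{\tau^n}\mu\right)^{1/n},
\end{equation}
with equality when $\tau$ is proportional to $\omega$.

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that $c\mu$ is attained by $\omega$. For every positive $\partial\bar\partial$-closed current $T$, \eqref{eq:AG} gives
\[
\int_MT\wedge\omega_0^{n-1}=\int_MT\wedge\omega^{n-1}\ge c^{\frac{n-1}n}V_\mu(T)\,.
\]
Hence $c\le\lambda$. Small multiples of $\mu$ are attained by Theorem \ref{T1}, so $\lambda>0$.

Now suppose that $c\mu$ is not attained. Let $\mathcal C$ be the set of forms $\omega^{n-1}$, where $\omega$ is a continuous Hermitian metric with $\omega^n>c\mu$. By Lemma \ref{L:alg} and the concavity of $\log\det$, this is a non-empty open convex subset of $C^0(\A^{n-1})$. It is disjoint from the affine space
\[
\omega_0^{n-1}+\sqrt{-1}\partial\bar\partial\,C^\infty(\A^{n-2})\,.
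\]
Indeed, Theorem \ref{T1} applied to a common element would show that $c\mu$ is attained.

The Hahn--Banach theorem gives a non-zero real $(1,1)$-current $T$ of order zero with
\[
\partial\bar\partial T=0\,,\qquad\int_MT\wedge\Psi\ge\int_MT\wedge\omega_0^{n-1}\quad\text{for all }\Psi\in\overline{\mathcal C}\,.
\]
The set $\mathcal C$ is stable under addition of semipositive forms, so $T$ is positive. In particular $\int_MT\wedge\omega_0^{n-1}>0$.

Represent $T$ by a pair $(\tau,\nu)$ as in the introduction. Choose uniformly bounded continuous semipositive forms $\tau_k$ converging to $\tau$ $\nu$-almost everywhere. For $\delta>0$, let $\omega_{k,\delta}$ and $\omega_\delta$ be the pointwise positive multiples of $\tau_k+\delta\omega_0$ and $\tau+\delta\omega_0$ with top power $c\mu$. Then $\omega_{k,\delta}^{n-1}\in\overline{\mathcal C}$. Dominated convergence and the equality case of \eqref{eq:AG} give
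\[
\int_MT\wedge\omega_0^{n-1}\le\int_M\frac{\tau\wedge\omega_\delta^{n-1}}\mu\,d\nu\le c^{\frac{n-1}n}\int_M\left(\frac{(\tau+\delta\omega_0)^n}\mu\right)^{1/n}d\nu\,.
\]
Letting $\delta\to0$, we obtain $0<\int_MT\wedge\omega_0^{n-1}\le c^{\frac{n-1}n}V_\mu(T)$. Thus $V_\mu(T)>0$ and $\lambda\le c$. This proves the first part.

Finally, let $\omega_0$ be K\"ahler and put $k:=\int_M\omega_0^n/\int_M\mu$. Yau's theorem provides a K\"ahler metric $\hat\omega=\omega_0+\sqrt{-1}\partial\bar\partial\phi$ with $\hat\omega^n=k\mu$. Moreover,
\[
\hat\omega^{n-1}=\omega_0^{n-1}+\sqrt{-1}\partial\bar\partial\Bigl(\phi\sum_{j=0}^{n-2}\hat\omega^j\wedge\omega_0^{n-2-j}\Bigr)\,.
\]
If $k=1$, then $\hat\omega$ attains $\mu$. If $k>1$, we apply Theorem \ref{T1} to $\hat\omega$. If $k<1$, the choice $T=\hat\omega$ gives $\lambda\le k<1$, so $\mu$ is not attained.
\end{proof}

\noindent The theorem leaves the endpoint $c=\lambda$ undecided when $\omega_0$ is not K\"ahler.

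\section{Examples}\label{S6}

\begin{es}
For $k\ge2$, the connected sum $\#_k(S^3\times S^3)$ carries complex structures with trivial canonical bundle, obtained by conifold transitions. Fu, Li and Yau \cite{FLY} proved that they are balanced. By Corollary \ref{C1}, each of their balanced classes contains a Chern-Ricci flat metric, that is, one for which the holomorphic volume form has constant length.
\end{es}

\begin{es}
The Iwasawa threefold has a holomorphic coframe with $d\zeta^1=d\zeta^2=0$ and $d\zeta^3=-\zeta^1\wedge\zeta^2$. The form
\[
S:=\sqrt{-1}\partial\bar\partial\bigl(\sqrt{-1}\,\zeta^3\wedge\bar\zeta^3\bigr)=\zeta^1\wedge\zeta^2\wedge\bar\zeta^1\wedge\bar\zeta^2
\]
is semipositive and nowhere zero. For any balanced $\omega_0$, the function $\det(\omega_0^2+sS)$ thus tends uniformly to infinity as $s\to+\infty$. By Theorem \ref{T1}, every positive volume form is attained in every balanced class. Here $\lambda=+\infty$, in contrast with the K\"ahler case.
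\end{es}

\begin{es}
Every Joyce hypercomplex manifold has a metric with $\partial\Omega=0$ \cite[Theorem 1.5]{FG}, and such a metric is quaternionic balanced. In quaternionic dimension at least three, Theorem \ref{T3} and a constant rescaling show that every positive volume form is the volume form of a quaternionic balanced metric. No invariance under the group is required.
\end{es}

\end{document}
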